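\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\wh}{\widehat}
\newcommand{\ms}{\mathscr}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\cha}{char}

\title{Field patching and the Hasse principle for torsors over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The purpose of this paper is to carry one of the main conclusions of field patching from curves to surfaces. We show that torsors under split simply connected groups, including $E_8$, satisfy the Hasse principle over the function field of a surface over a complete discretely valued field. In characteristic zero, and so for $p$-adic surfaces, we obtain the same for quasi-split groups.

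In all that follows $K$ is a complete discretely valued field, $T$ is its valuation ring, $t$ is a uniformizer and $k = T/tT$. We write $L$ for the function field of a smooth projective geometrically connected surface over $K$.

Field patching was introduced in \cite{HH}. It yields local-global principles over function fields of $K$-curves, for rational groups by \cite{HHK} and for retract rational groups by Krashen \cite{Kr}. Versions in terms of valuations are given in \cite{CTPS, Me, GP2, BS}. All of these concern curves. In higher dimension there are the cohomological Hasse principles conjectured by Kato (see \cite{KS}). For $L$ these concern cohomology of degree $3$ when $k$ is separably closed, and of degree $4$ when $k$ is finite, so that for a $p$-adic surface they do not reach even the Rost invariant of a torsor. Moreover the statement for curves is false for surfaces, already for the rational group $PGL_2$. Our proof regards $L$ as the function field of a curve over $F = K(x)$, and has two parts.

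\medskip\noindent
\textbf{Patching without a group:} A smooth $F$-variety which is retract rational over every patch has an $F$-point (Theorem~\ref{gluing}). No group need act on it.

\medskip\noindent
\textbf{Rationality of spaces of reductions:} To a torsor over $L$ we attach a smooth $F$-variety which parametrizes certain reductions of its structure group. This variety is rational over each patch on which the torsor is trivial (Theorem~\ref{rationality}).

\medskip
The idea of replacing a problem on a surface by one about a space of sections over a curve is that of de Jong, He and Starr \cite{dJHS}, in their proof of Serre's Conjecture~II for surfaces over algebraically closed fields. Rational connectedness suffices for them. We need rationality, over fields which are not closed and for curves of any genus.

Two natural extensions are not obtained here. We do not treat retract rational simply connected groups which are not quasi-split, and for small residue characteristics we need all valuations of rank one rather than the divisorial ones alone.

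\section{Valuations and local-global principles}

\subsection{Fields associated to valuations and to patches}

\begin{defn}[Valuations]
For a finitely generated extension $M/K$, let $\Omega_M$ be the set of rank one valuations of $M$ whose ring contains $T$, and let $M_v$ be the completion at $v \in \Omega_M$. We call $v$ \textbf{divisorial} if its ring is the local ring at a point of codimension one on a normal proper $T$-scheme with function field $M$. A torsor over $M$ is \textbf{locally trivial} if it has an $M_v$-point for every $v \in \Omega_M$.
\end{defn}

An element of $\Omega_M$ is either trivial on $K$ or induces its given valuation. For curves we will use the following result.

\begin{thm}[Mehmeti \cite{Me}] \label{mehmeti}
Let $K'$ be complete for a valuation of rank one, let $M$ be the function field of a curve over $K'$, and let $G$ be a connected rational linear algebraic group over $M$. A $G$-torsor is trivial if it is trivial over the completion of $M$ at every rank one valuation which extends that of $K'$ or is trivial on $K'$.
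\end{thm}

For patches we keep the conventions of \cite[\S\S 2.1, 3]{Kr}.

\begin{defn}[Patches]
Let $F$ be the function field of a smooth projective $K$-curve. A \textbf{model} of $F$ is a normal projective $T$-curve $\wh X$ with function field $F$, whose reduced closed fiber has normal crossings, together with a finite map $f : \wh X \to \PP^1_T$ sending the singular points of that fiber to $\infty$. A \textbf{patch} $\xi$ is either a closed point $P$ above $\infty$, or a component $U$ of the complement of these points in the reduced closed fiber. We let $\wh R_P$ be the complete local ring at $P$, and $\wh R_U$ the $t$-adic completion of the ring of functions regular along $U$. The fraction field of $\wh R_\xi$ is denoted $F_\xi$.
\end{defn}

\subsection{Local-global principles on surfaces}

The next two theorems are the main results of the paper.

\begin{thm}[Hasse principle on surfaces] \label{main}
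Let $G$ be a semisimple simply connected group over $L$. Suppose that $G$ is split, or that $G$ is quasi-split and $\cha K = 0$. Then every locally trivial $G$-torsor over $L$ is trivial.
\end{thm}

No assumption is made here on the residue field $k$.

\begin{thm}[Hasse principle for divisorial valuations] \label{divisorial}
Let $G$ be as in Theorem~\ref{main} and absolutely almost simple. Suppose that the order of its absolute Weyl group is invertible in $k$. Then the map
\[ H^1(L, G) \to \prod_{v \text{ divisorial}} H^1(L_v, G) \]
has trivial kernel.
\end{thm}

For instance, this applies to $E_8$ over $\mathbb Q_p(x,y)$ for every $p > 7$. Both the hypothesis on the group and the bound on the dimension are needed:

\begin{prop}[Sharpness] \label{sharp}
Let $K = \mathbb Q_p(\sqrt{-1})$ with $p$ odd. There are nontrivial, locally trivial torsors under $PGL_2$ over the function field of a $K$-surface, and under the split group $G_2$ over the function field of a $K$-threefold.
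\end{prop}

These results are proved in Section~\ref{proofs}. We record two consequences of the split case of Theorem~\ref{main}, using a standard fact which will recur.

\begin{lem} \label{borel}
A torsor $E$ under a quasi-split semisimple simply connected group $G$ over a field is trivial if and only if the twist of $G$ by $E$ is quasi-split.
\end{lem}
\begin{proof}
The twist is quasi-split exactly when $E$ reduces to a Borel subgroup $B$. Since $B$ is an extension of a quasi-trivial torus by a split unipotent group, all $B$-torsors are trivial.
\end{proof}

\begin{cor}[Local-global principle for splitting] \label{splitting}
A semisimple $L$-group of inner type is split if and only if its Tits algebras are split and it is split over $L_v$ for all $v \in \Omega_L$. In particular a group of type $G_2$, $F_4$ or $E_8$ which is split over every $L_v$ is split.
\end{cor}
\begin{proof}
If its Tits algebras are split, the group is the twist of a split group by a torsor under the simply connected cover. By Lemma~\ref{borel} this torsor is locally trivial, and Theorem~\ref{main} applies.
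\end{proof}

\begin{cor}[Local-global principle for $I^3$] \label{witt}
If $\cha K \neq 2$, then a quadratic form in $I^3(L)$ which is hyperbolic over every $L_v$ is hyperbolic.
\end{cor}
\begin{proof}
Apply Corollary~\ref{splitting} to its special orthogonal group, after adding three hyperbolic planes.
\end{proof}

\section{Patching without a group}

\subsection{Locally retract rational varieties}

Recall that a variety $Z$ is \textbf{retract rational} if there are a dense open $Z' \subset Z$, an open $V \subset \A^n$, and morphisms $i : Z' \to V$ and $p : V \to Z'$ with $pi = \mathrm{id}$.

\begin{thm}[Local-global principle for locally retract rational varieties] \label{gluing}
Let $F$ be the function field of a smooth projective $K$-curve, $\wh X$ a model of $F$, and $Z$ a smooth geometrically integral $F$-variety. If $Z_{F_\xi}$ is retract rational for every patch $\xi$, then $Z(F) \neq \emptyset$.
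\end{thm}

When $Z$ is a torsor under a retract rational group, this is Krashen's theorem. The proof uses the successive approximation of \cite[Theorem~2.5]{HHK}, with two unrelated parametrizations of $Z$ in place of a group law.

\begin{proof}
We may assume $Z$ affine. Let $F'$ be the function field of $\PP^1_T$. For each of the two patches $\zeta$ of $\PP^1_T$, the ring $F \otimes_{F'} F'_\zeta$ is the product of the fields $F_\xi$ with $\xi$ above $\zeta$ \cite[Lemma~6.2]{HH}. The Weil restriction $\mathrm R_{F/F'} Z$ is smooth and geometrically integral \cite[\S A.5]{CGP}. It is retract rational over each $F'_\zeta$, because Weil restriction preserves open immersions and affine spaces. So we may assume $\wh X = \PP^1_T$.

Let $R_1 = \wh R_\infty$ and $R_2 = \wh R_{\A^1}$, and let $R_0$ be the completion of the localization of $R_1$ at $(t)$. Write $F_j$ for the fraction field of $R_j$. Then $F_1$ is dense in $F_0$, the rings $R_1, R_2$ are $t$-adically complete, and by \cite[\S 3.4]{Kr} we have
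\[ F_1 \cap F_2 = F, \qquad R_1 + R_2 = R_0 . \]
Shrink $Z$ so that it has an \'etale map $\pi : Z \to \A^d$. For $j = 1, 2$ choose $i_j : Z_j \to V_j \subset \A^{n_j}$ and $p_j : V_j \to Z_j$ over $F_j$, as in the definition of retract rationality. As $Z_2(F_2)$ is Zariski dense in $Z_{F_0}$, there is a point $z \in Z_2(F_2) \cap Z_1(F_0)$. Put $b_j = i_j(z)$.

The differential $J_j$ of $\pi p_j$ at $b_j$ is surjective, since $p_j i_j = \mathrm{id}$. The matrix $J_2$ has entries in $F_2$, so there is a matrix $A_2$ over $F_2$ with $J_2 A_2 = -1$. By density there is a matrix $A_1$ over $F_1$ with $J_1 A_1 \equiv 1 \pmod t$. Consider
\[ \Psi(\delta, u, w) = \pi p_1(b_1 + \delta + A_1 u) - \pi p_2(b_2 + A_2 w). \]
This rational map over $F_0$ is regular and zero at the origin. By its Taylor expansion, if $m$ is large then
\begin{equation} \label{taylor}
\Psi(\delta, u + u', w + w') \equiv \Psi(\delta, u, w) + u' + w' \pmod{t^{r+1}}
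\end{equation}
whenever $\delta, u, w$ have entries in $t^m R_0$ and $u', w'$ have entries in $t^r R_0$ with $r \geq m$. We also take $m$ so large that for such $\delta, u, w$ the points $p_1(b_1 + \delta + A_1 u)$ and $p_2(b_2 + A_2 w)$ are defined and lie in a $t$-adic neighborhood of $z$ on which $\pi$ is injective.

Choose $\delta$ such that $b_1 + \delta$ has entries in $F_1$, and so small that $\delta$ and $\Psi(\delta, 0, 0)$ vanish modulo $t^m$. Start from $u = w = 0$. If $\Psi(\delta, u, w) \equiv 0 \pmod{t^r}$, write $-\Psi(\delta, u, w) = u' + w'$ with $u' \in t^r R_1^d$ and $w' \in t^r R_2^d$. By \eqref{taylor}, the pair $(u + u', w + w')$ is a solution modulo $t^{r+1}$. In the limit we obtain $u \in t^m R_1^d$ and $w \in t^m R_2^d$ with $\Psi(\delta, u, w) = 0$. Therefore
\[ p_1(b_1 + \delta + A_1 u) = p_2(b_2 + A_2 w) \]
in $Z(F_0)$. The left side lies in $Z(F_1)$ and the right side in $Z(F_2)$, so the coordinates of this point lie in $F$.
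\end{proof}

\section{Rationality of spaces of reductions}

\subsection{Overview and preliminaries}

In this section $F$ is an arbitrary field, and $C$ is a smooth projective geometrically connected $F$-curve of genus $g$, with an ample line bundle $\mc O(1)$. We aim at the following statement.

\begin{thm}[Passing from $F$ to $F(C)$] \label{transfer}
Let $(F_\xi)$ be a finite family of extensions of $F$. Suppose that every smooth geometrically integral $F$-variety which is rational over each $F_\xi$ has an $F$-point. Let $G$ be a split semisimple simply connected group, and $E$ a $G$-torsor over $F(C)$. If $E$ is trivial over each $F_\xi(C)$, and over the completion of $F(C)$ at each closed point of $C$, then $E$ is trivial.
\end{thm}

We will lower the rank of $G$ by finding a section of a bundle of cones over flag varieties. Away from codimension two such a cone is a tower of affine bundles. A section can be built one floor at a time by solving linear equations, provided that a cohomology group vanishes on each floor.

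Perrin \cite{Pe} used towers of this kind to study rational curves on flag varieties; see also \cite{KP} for rationality in that setting. There it is enough that the vector bundles in the tower be globally generated. For us trivial summands would create obstructions, and the point is to choose the tower so that they do not occur.

\subsection{Free sections}

Let $\ms Y \to C$ be a smooth quasi-projective morphism, and $\Sec(\ms Y)$ the $F$-scheme of its sections.

\begin{defn}
A section $y$, over an algebraically closed extension of $F$, is \textbf{$n$-free} if $H^1(C, y^* T_{\ms Y/C}(-D)) = 0$ for all effective divisors $D$ of degree at most $n$. These sections form an open subscheme $\Sec^n(\ms Y)$ of $\Sec(\ms Y)$.
\end{defn}

We use three standard facts from deformation theory (compare \cite[II.1.7, II.3.5, II.3.7]{Ko}). The scheme $\Sec^n(\ms Y)$ is smooth. Evaluation at $r \leq n$ distinct geometric points of $C$ is a smooth map to the product of the fibers. For $n \geq 1$ the map $C \times \Sec^n(\ms Y) \to \ms Y$ is smooth, so that the sections which avoid a given closed set of codimension at least two form a dense open subset.

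\begin{defn}
Let $\ms V$ be a vector bundle on $C$. A subbundle $\ms S$ of its pullback to $\ms Y$ is \textbf{spanning} if, for each geometric point $c$ of $C$, the subspaces $\ms S_y$ with $y \in \ms Y_c$ span $\ms V_c$.
\end{defn}

\begin{lem}[Vanishing for general sections] \label{vanishing}
Given $\ms V$ and $n \geq 0$, there is an integer $h(\ms V, n)$ with the following property. Let $\ms Y \to C$ be as above, with geometrically irreducible fibers. Let $\ms S \subset \ms V_{\ms Y}$ be a spanning subbundle, with quotient $\ms Q$, and let $n' \geq h(\ms V, n)$. Then for all $y$ in a dense open subset of $\Sec^{n'}(\ms Y)$, we have
\[ H^1(C, y^* \ms Q(-D)) = 0 \]
for all effective $D$ of degree at most $n$.
\end{lem}
\begin{proof}
We may suppose $F$ algebraically closed. Fix a line bundle $A$ of degree $n + g$, and set
\[ \Lambda = \Hom(\ms V, \omega_C \otimes A), \qquad h(\ms V, n) = \dim \Lambda . \]
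By Riemann--Roch, $A^{-1}$ embeds in $\mc O(-D)$ for every $D$ as above. So it is enough to obtain $H^1(C, y^* \ms Q \otimes A^{-1}) = 0$. By Serre duality this group is dual to the space of those $\varphi \in \Lambda$ which vanish on $y^* \ms S$.

Suppose we have chosen distinct points $c_1, \dots, c_r \in C$ and points $y_i \in \ms Y_{c_i}$, and that some nonzero $\varphi \in \Lambda$ vanishes on every $\ms S_{y_i}$. Choose a new point $c_{r+1}$ at which $\varphi$ is nonzero. As $\ms S$ is spanning, there is a point $y_{r+1}$ above it with $\varphi(\ms S_{y_{r+1}}) \neq 0$. Each such step lowers the dimension of the space of such $\varphi$. Hence for some $r \leq \dim \Lambda$ only $\varphi = 0$ vanishes on all the $\ms S_{y_i}$.

This is an open condition on $(y_i)$, so it holds on a dense open subset of the irreducible variety $\prod_i \ms Y_{c_i}$. Evaluation at the $c_i$ is smooth, so the preimage of this subset is dense in $\Sec^{n'}(\ms Y)$.
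\end{proof}

It will be important that $h(\ms V, n)$ does not depend on $\ms Y$.

\subsection{A tower of affine bundles} \label{tower section}

Let $G$ be split and simply connected of type $D_r$ with $r \geq 4$, or $E_r$ with $r = 6, 7, 8$. Fix a split maximal torus $\TT$ and opposite Borel subgroups $B, B^-$ containing it. We write $\beta \geq \gamma$ when $\beta - \gamma$ is a nonnegative combination of simple roots. In Bourbaki's numbering, let $\alpha = \alpha_1$ for $D_r$ and $\alpha = \alpha_r$ for $E_r$. A \textbf{Levi root} will mean a positive root in which $\alpha$ does not occur.

\begin{lem} \label{roots}
Let $\gamma$ be a Levi root and $\delta$ a root with $\delta \geq 2\gamma$. Then $\delta \geq \gamma'$ for some Levi root $\gamma' > \gamma$.
\end{lem}

The proof is a short inspection of Dynkin diagrams, which we postpone to Section~\ref{roots proof}.

Let $P \supset B$ be the maximal parabolic subgroup attached to $\alpha$. Because $G$ is simply connected, the fundamental weight $\omega$ of $\alpha$ is a character of $P$. Put
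\[ P' = \ker \omega, \qquad Y = G/P' . \]
The group $\Gm = P/P'$ acts on $Y$, commuting with $G$. Let $Q \supset B^-$ be the parabolic subgroup whose Levi factor has roots $\pm \alpha$.

\begin{prop} \label{tower}
There are homogeneous $Q$-varieties $Y_i$ and $Q \times \Gm$-equivariant maps
\[ Y \supset Y_{m+1} \to Y_m \to \dots \to Y_1 \]
with the following properties.
\begin{enumerate}
\item $Y_{m+1}$ is open in $Y$, with complement of codimension at least two.
\item $Y_1 = V \setminus \{0\}$, where $V$ is a two dimensional representation of $Q$, and $\Gm$ acts by scalar multiplication.
\item For $1 \leq i \leq m$ there are a representation $\mf n_i$ of $Q$, on which $\Gm$ acts trivially, and an equivariant line subbundle $\ms S_i \subset \mf n_i \otimes \mc O_{Y_i}$ whose fibers span $\mf n_i$, such that $Y_{i+1} \to Y_i$ is an equivariant torsor under the quotient bundle $\ms Q_i$.
\end{enumerate}
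\end{prop}
\begin{proof}
List the Levi roots as $\gamma_1, \dots, \gamma_m$ in order of nondecreasing height. Let $I_i$ be the set of roots $\beta$ with $\beta \geq \gamma_j$ for some $j \geq i$. Then $I_1$ consists of all positive roots except $\alpha$, and $I_{m+1}$ is empty. A root obtained from an element of $I_i$ by adding a positive root, or by subtracting $\alpha$, is again in $I_i$. Hence the root groups $U_{-\beta}$ with $\beta \in I_i$ directly span a normal subgroup $N_i$ of $Q$, and $N_1$ is the unipotent radical. Put
\[ Y_i = Q / N_i (Q \cap P') . \]

The variety $Y_{m+1}$ is the $Q$-orbit of the base point of $Y$. It is the preimage of the union of the $B^-$-orbits in $G/P$ indexed by $1$ and $s_\alpha$. These are the only Schubert cells of codimension at most one, which gives (1). The action of $\Gm$ passes to each $Y_i = N_i \backslash Y_{m+1}$. Since $\langle \omega, \alpha^\vee \rangle = 1$, the representation $V$ of $Q/N_1$ with highest weight $\omega$ has dimension two. The image of $Q \cap P'$ is the stabilizer of a highest weight vector, which gives (2).

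Let $J_i = I_i \setminus I_{i+1}$. Every element of $J_i$ is at least $\gamma_i$, and $\gamma_i$ is the only Levi root in $J_i$. If $\beta, \beta' \in J_i$ and $\beta + \beta'$ is a root, then $\beta + \beta' \in I_{i+1}$ by Lemma~\ref{roots}. Therefore
\[ \mf n_i := N_i / N_{i+1} = \prod_{\beta \in J_i} U_{-\beta} \]
is a vector group. As $G$ is simply laced, the nontrivial commutator relations have the form $[u_a(x), u_b(y)] = u_{a+b}(\pm xy)$, and so $Q$ acts linearly on $\mf n_i$.

The group $\mf n_i$ acts transitively on the fibers of $Y_{i+1} \to Y_i$. The stabilizer of the base point is the image of $N_i \cap P'$, which is the line $U_{-\gamma_i}$. This line is stable under $N_i (Q \cap P')$, so its translates form an equivariant subbundle $\ms S_i$ on $Y_i$, and $Y_{i+1}$ is a torsor under the quotient.

The fibers of $\ms S_i$ span the $Q$-submodule generated by $U_{-\gamma_i}$. Any $\beta \in J_i$ is joined to $\gamma_i$ by an increasing chain of roots whose successive differences are simple, as is true of any two comparable positive roots. Such a chain stays in $J_i$. The commutator relations then show that the submodule contains $U_{-\beta}$, and (3) follows.
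\end{proof}

\subsection{Rationality}

Keep the notation of Section~\ref{tower section}. For a $G$-torsor $\ms E$ over $C$ and an integer $e$, let $\ms Y(e) \to C$ be the twist of $Y$ by the $G \times \Gm$-torsor given by $\ms E$ and $\mc O(e)$. Its generic fiber is that of $\ms E / P'$.

\begin{thm}[Rationality of spaces of reductions] \label{rationality}
Let $F'/F$ be an extension such that $\ms E$ is trivial over $F'(C)$. Then for every sufficiently large $n$, and every $e$ sufficiently large in terms of $n$, the smooth $F$-scheme $\Sec^n(\ms Y(e))$ is nonempty, geometrically integral, and rational over $F'$.
\end{thm}
\begin{proof}
We may assume $F' = F$. As $\ms E/Q$ is proper over $C$ and has a rational section, $\ms E$ reduces to $Q$ over all of $C$. Twisting Proposition~\ref{tower} by this reduction and by $\mc O(e)$ gives a tower
\[ \ms Y(e) \supset \ms Y_{m+1} \to \dots \to \ms Y_1 = \ms V(e) \setminus \{0\} \]
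of smooth $C$-schemes with geometrically irreducible fibers. Here $\ms V$ has rank two, and $\ms Y_{i+1} \to \ms Y_i$ is a torsor under a bundle $\ms Q_i$, which is the quotient of the pullback of a bundle $\ms N_i$ on $C$ by a spanning subbundle. Neither $\ms V$ nor the $\ms N_i$ depend on $e$. Fix $n \geq 1$ with $n \geq h(\ms N_i, 0)$ for all $i$, and write $Z = \Sec^n(\ms Y(e))$.

We first define open subschemes $M_i \subset \Sec(\ms Y_i)$. Let $M_1 = \Sec(\ms Y_1)$, which is open in the affine space $H^0(C, \ms V(e))$. Let $M_i' \subset M_i$ be the open set where $H^1(C, y^* \ms Q_i) = 0$, and let $M_{i+1}$ be its preimage. By cohomology and base change, $M_{i+1} \to M_i'$ is a torsor under the vector bundle with fibers $H^0(C, y^* \ms Q_i)$. It follows that the open subscheme $M_{m+1}$ of $\Sec(\ms Y(e))$ is either empty, or geometrically integral and rational.

Next, $Z \cap M_{m+1}$ is dense in $Z$. Indeed the sections which lie in $\ms Y_{m+1}$ are dense, by Proposition~\ref{tower}(1). Among these, each of the conditions $H^1(C, y^* \ms Q_i) = 0$ holds on a dense open set, by Lemma~\ref{vanishing} applied on $\ms Y_{m+1}$.

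It remains to see that $Z$ is nonempty for large $e$. Put $n_{m+1} = n$ and $n_i = \max\{n_{i+1}, h(\ms N_i, n_{i+1})\}$, and work over an algebraic closure. For large $e$ the rank two bundle $\ms V(e)$ has a nowhere vanishing section, and this is an $n_1$-free section of $\ms Y_1$. Suppose that $\ms Y_i$ has an $n_i$-free section. By Lemma~\ref{vanishing} it has one, say $y$, with $H^1(C, y^* \ms Q_i(-D)) = 0$ for all effective $D$ of degree at most $n_{i+1}$. Taking $D = 0$ shows that $y$ lifts to a section $y'$ of $\ms Y_{i+1}$. The exact sequence
\[ 0 \to y^* \ms Q_i \to y'^* T_{\ms Y_{i+1}/C} \to y^* T_{\ms Y_i/C} \to 0 \]
shows that $y'$ is $n_{i+1}$-free. By induction $Z$ is nonempty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
We may assume $G$ almost simple. In types $A$ and $C$ all torsors are trivial. Suppose that $G$ has type $D$ or $E$, and argue by induction on the rank.

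Spread $E$ out over an open subset of $C$, and glue it to trivial torsors over the complete local rings at the remaining points. This gives a torsor $\ms E$ over $C$. There are finitely many $\xi$, so we can choose $n$, and then $e$, such that Theorem~\ref{rationality} applies to every $F_\xi$. The hypothesis, applied to a nonempty affine open subset of $\Sec^n(\ms Y(e))$, gives a section of $\ms Y(e)$ over $F$. Thus $E$ is induced by a $P'$-torsor $E'$ over $F(C)$.

For any field $M \supset F$, the group $G(M)$ is transitive on $(G/P)(M)$ and $\omega : P(M) \to M^\times$ is onto. So $G(M)$ is transitive on $Y(M)$, which says that $H^1(M, P') \to H^1(M, G)$ has trivial kernel. Hence $E'$ is trivial over every field over which $E$ is. Now $P'$ is an extension, by a split unipotent group, of the derived group $G'$ of a Levi factor of $P$. The group $G'$ is split, simply connected and simply laced, of smaller rank. By induction the $G'$-torsor induced by $E'$ is trivial, and therefore so are $E'$ and $E$.

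The remaining types follow, because each of the inclusions
\[ \Spin_{2r+1} \subset \Spin_{2r+2}, \qquad G_2 \subset \Spin_8, \qquad F_4 \subset E_6 \]
has trivial kernel on $H^1$. By Lemma~\ref{borel} this amounts to three classical facts. A subform of codimension one in a hyperbolic form of dimension $2r + 2$ has a totally isotropic subspace of dimension $r$. An octonion algebra with hyperbolic norm is split. An Albert algebra whose norm is isometric to that of the split one is an isotope of the split one, and so is split (see \cite{GPR}).
\end{proof}

\subsection{Proof of Lemma~\ref{roots}} \label{roots proof}

If $\alpha$ does not occur in $\delta$, take $\gamma' = \delta$. Otherwise the support $\Delta$ of $\delta$ is a connected diagram having $\alpha$ as an end vertex. So $\Delta' = \Delta \setminus \{\alpha\}$ is connected, and it contains the support of $\gamma$. The possibilities for $(\Delta, \Delta')$, with the heights of their highest roots, are as follows, where $D_3 = A_3$.
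\[
\begin{array}{c|ccccc}
\Delta & A_s \ (s \geq 2) & D_s \ (s \geq 4) & E_6 & E_7 & E_8 \\
\text{height} & s & 2s - 3 & 11 & 17 & 29 \\ \hline
\Delta' & A_{s-1} & D_{s-1} & D_5 & E_6 & E_7 \\
\text{height} & s - 1 & 2s - 5 & 7 & 11 & 17
\end{array}
\]
In every column the first height is at most twice the second. Since $\delta \geq 2\gamma + \alpha$, it follows that $\gamma$ is not the highest root of $\Delta'$. Hence $\gamma' = \gamma + a$ is a root for some $a \in \Delta'$. The coefficient of $a$ in $\delta$ is positive and at least twice its coefficient in $\gamma$, so $\delta \geq \gamma'$. \qed

\section{From valuations to patches} \label{proofs}

\subsection{Proof of Theorem~\ref{main}}

By Bertini's theorem, a general pencil of hyperplane sections gives $L = F(C)$, where $F = K(x)$ and $C$ is a smooth projective geometrically connected $F$-curve. Suppose first that $G$ is split, and let $E$ be a locally trivial $G$-torsor over $L$. The closed points of $C$ define elements of $\Omega_L$, so $E$ is trivial over the completions at these points. The same then holds after any algebraic extension of $F$.

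\begin{lem} \label{henselian}
For $w \in \Omega_F$, let $F_w^h$ be the henselization of $F$ at $w$. Then $E$ is trivial over $F_w^h(C)$.
\end{lem}
\begin{proof}
We first apply Theorem~\ref{mehmeti} to $F_w(C)$; the group $G$ is rational because it is split. Let $v$ be a valuation as in that theorem. If $v$ is nontrivial on $L$, its restriction lies in $\Omega_L$, and $E$ is trivial at $v$. Otherwise $v$ comes from a closed point $c$ of $C_{F_w}$ lying over the generic point of $C$. The residue field of $c$ is finite over $F_w$, hence complete, and it contains $L_{v'}$ for some $v' \in \Omega_L$ extending $w$. So $E$ is trivial over this residue field, and by Hensel's lemma it is trivial at $v$. We conclude that $E$ is trivial over $F_w(C)$.

As $w$ has rank one, the henselian field $F_w^h$ is dense in $F_w$. So a smooth $F_w^h$-variety with an $F_w$-point has an $F_w^h$-point. Now apply Theorem~\ref{transfer} over $F_w^h$, with the single extension $F_w$.
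\end{proof}

The next lemma is a compactness argument of the kind used in \cite{HHKP}.

\begin{lem} \label{patches}
There is a model of $F$ such that $E$ is trivial over $F_\xi(C)$ for every patch $\xi$.
\end{lem}
\begin{proof}
Let $O$ be a valuation ring of $F$ which dominates $T$. It has finite rank, so it has a coarsening $w \in \Omega_F$, and the fraction field of its henselization contains $F_w^h$. The ring $O$ is the filtered union of the local rings at its centers on regular projective $T$-curves with function field $F$, and henselization commutes with such unions. By Lemma~\ref{henselian} we can therefore find such a curve $X_O$, and a connected \'etale $X_O$-scheme $V_O$, such that $E$ is trivial over $F(V_O)(C)$ and the center of $O$ lifts to $V_O$ with the same residue field. This lift extends to a section over a reduced locally closed subset $A_O$ of the closed fiber which contains the center.

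The valuation rings dominating $T$ form a compact space in the constructible topology, and those centered in $A_O$ form an open subset. So finitely many of these subsets cover. Choose a regular projective $T$-curve $\wh X$ with function field $F$, whose reduced closed fiber has normal crossings, and which dominates the corresponding curves $X_O$. Every point of its closed fiber is the center of a valuation ring, so the preimages of the finitely many sets $A_O$ cover that fiber.

Any finite set of closed points lies above $\infty$ for some finite map $\wh X \to \PP^1_T$ \cite[Proposition~6.6]{HH}. We may thus make $\wh X$ into a model in such a way that each patch $\xi$ maps into one of the sets $A_O$. Since $V_O$ is \'etale over $X_O$ and $\wh R_\xi$ is complete along $\xi$, the section over $\xi$ extends to an $X_O$-morphism $\Spec \wh R_\xi \to V_O$. This embeds $F(V_O)$ in $F_\xi$ over $F$.
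\end{proof}

By Theorem~\ref{gluing}, the fields $F_\xi$ of Lemma~\ref{patches} satisfy the hypothesis of Theorem~\ref{transfer}. Hence $E$ is trivial. This proves the split case, and with it Corollaries~\ref{splitting} and~\ref{witt}.

Now let $G$ be quasi-split and $\cha K = 0$. A finite extension of $L$ is the function field of a smooth projective geometrically connected surface over a finite extension of $K$. By Shapiro's lemma we may therefore assume that $G$ is absolutely almost simple, and by the above that it is not split.

If $G = \Spin(q)$ has type ${}^2D_r$, then $E$ gives a form $q'$ with $q' - q \in I^3(L)$, and $q' \cong q$ by Corollary~\ref{witt}. If $G = SU(h)$ has type ${}^2A_r$, then $E$ gives a hermitian form $h'$ with the rank and discriminant of $h$. The quadratic trace forms of $h$ and $h'$ differ by an element of $I^3(L)$, so they are isometric, and $h' \cong h$ by Jacobson's theorem. In both cases $E$ is trivial by Lemma~\ref{borel}.

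For the types ${}^3D_4$, ${}^6D_4$ and ${}^2E_6$ we use two known facts; see \cite{Ga} and \cite[\S\S 38, 40]{KMRT}. The Rost invariant of $G$ has trivial kernel. Moreover $G$ embeds with Rost multiplier one in a split simply connected group, of type $F_4$ in the first two cases and $E_7$ in the last. The torsor under this larger group induced by $E$ is locally trivial, hence trivial. So the Rost invariant of $E$ vanishes, and $E$ is trivial. \qed

\subsection{Proof of Theorem~\ref{divisorial}}

We adapt to dimension three the use of tame torsors in \cite{GP1}. Let $E$ be trivial at all divisorial valuations, and let $X$ be the variety of Borel subgroups of the twist of $G$ by $E$. By Lemma~\ref{borel} and Theorem~\ref{main}, it suffices to show that $X(L_v) \neq \emptyset$ for each $v \in \Omega_L$.

Let $G_0$ be the split adjoint $T$-group of the type of $G$, with split maximal torus $\TT$. Then $X$ is the twist of the scheme of Borel subgroups of $G_0$ by an $\Aut(G_0)$-torsor. Let $W'$ be the automorphism group of the root system. Its order $n$ has the same prime factors as the order of the Weyl group, so $2n$ is invertible in $T$.

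We first reduce the structure group to a finite group, as in \cite{CGR}. Maximal tori exist, so the torsor reduces to the normalizer $N$ of $\TT$ in $\Aut(G_0)$, which is an extension of $W'$ by $\TT$. The Tits lifts of the simple reflections and the pinned automorphisms give a splitting $N/\TT[2] = (\TT/\TT[2]) \rtimes W'$. The first cohomology of any $W'$-twist of $\TT/\TT[2]$ is killed by $n$. So the induced torsor under $N/\TT[2n]$ reduces to $W'$. Hence our torsor reduces to the preimage $\Gamma$ of $W'$ in $N$, a finite \'etale $T$-group whose order $d$ is invertible in $T$.

By resolution of singularities in dimension three \cite{CP} and embedded resolution of surfaces \cite{CJS}, there is a regular proper $T$-scheme with function field $L$ on which this $\Gamma$-torsor extends to the complement of a strict normal crossings divisor. Let $s$ be the center of $v$ and $\kappa$ its residue field. Choose regular parameters $x_1, \dots, x_r$ at $s$ such that the divisor is locally contained in $x_1 \cdots x_r = 0$. Let $A$ be the henselian local ring at $s$, and put
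\[ A' = A[x_1^{1/d}, \dots, x_r^{1/d}], \qquad \mu = (\mu_d)^r . \]
By Abhyankar's lemma and purity, the pullback of the $\Gamma$-torsor extends uniquely over $A'$. The pullback of $X$ therefore extends to a smooth projective $A'$-scheme $\ms X$, with an action of $\mu$ compatible with that on $A'$.

We claim that the closed fiber of $\ms X$ has a $\kappa$-point fixed by $\mu$. The order of vanishing at $s$ is a divisorial valuation $w$, with residue field $\kappa(x_2/x_1, \dots, x_r/x_1)$. Compose $w$ with the lexicographic monomial valuation of this field, and let $M$ be the henselization of $L_w$ at the composite. Its valuation ring dominates $A$, its residue field is $\kappa$, and the values of the $x_i$ are a basis of its value group. So $M' = M \otimes_A A'$ is a totally ramified field extension of $M$. By hypothesis $X$ has an $M$-point, which gives a $\mu$-equivariant $M'$-point of $\ms X$. By properness this specializes to a $\kappa$-point, and that point is fixed by $\mu$.

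Since $\mu$ is linearly reductive and $\ms X$ is smooth, the fixed point lifts to an equivariant section over the Artin ring $A' \otimes_A \kappa$. For the same reason the scheme $(\mathrm R_{A'/A} \ms X)^\mu$ of equivariant sections is smooth over $A$. By Hensel's lemma there is an equivariant section over $A'$. It descends to a point of $X$ over $A \otimes_{\mc O_s} L$. As $A$ maps to the valuation ring of $L_v$, we get $X(L_v) \neq \emptyset$. \qed

\subsection{Proof of Proposition~\ref{sharp}}

We use products of elliptic curves, following Gabber's appendix to \cite{CT}. Choose $s_1, s_2, s_3 \in tT$ algebraically independent over $\mathbb Q$. Let $C_i$ be the elliptic curve
\[ y_i^2 = x_i (x_i - 1)(x_i - s_i), \]
and put $f_i = x_i - 1$. A square root of $f_i$, or equivalently of $1 - s_i/x_i$, defines an \'etale double cover of $C_i$. This cover splits at every point with values in a complete valued extension of $K$. Indeed if $|x_i| < 1$ then $f_i$ reduces to $-1$, and otherwise $1 - s_i/x_i$ reduces to $1$.

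Through the subgroups $(\mu_2)^2 \subset PGL_2$ and $(\mu_2)^3 \subset G_2$, these covers give torsors on $C_1 \times C_2$ and on $C_1 \times C_2 \times C_3$. Their generic fibers correspond to the quaternion and octonion algebras with norms $\langle\!\langle f_1, f_2 \rangle\!\rangle$ and $\langle\!\langle f_1, f_2, f_3 \rangle\!\rangle$.

Both torsors are trivial at closed points, by the splitting just observed. Let $z$ be a point of positive dimension, and suppose that the torsor is trivial at all points of smaller dimension. Then its fiber at $z$ is locally trivial. For a valuation which is nontrivial on $K$ this holds because the covers split, and for any other valuation it follows from Hensel's lemma at its center. If $z$ is not the generic point, its fiber is then trivial, by Theorem~\ref{mehmeti} in dimension one and by Theorem~\ref{main} for $G_2$ in dimension two. By induction, both generic fibers are locally trivial.

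Finally, the two Pfister forms are anisotropic, even after extending constants to $\overline K$. By algebraic independence there is a valuation $u$ of $\overline K$, trivial on $\mathbb Q$, with $u(s_i - 1) > 0$ for all $i$. Extend it to $\overline K(x_1, x_2, x_3)$ by giving the $f_i$ rationally independent positive values, infinitesimal with respect to $u(\overline K^\times)$. Then $x_i (x_i - 1)(x_i - s_i)/f_i^2$ reduces to $1$, so the function field of the product embeds in the henselization. The values of the $f_i$ are independent modulo $2$ in its value group, and so the forms are anisotropic there. \qed

\end{document}
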